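\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}

\begin{document}

\title{Hausdorff dimension and sets of uniqueness for spherical summation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a subset $E$ of the torus $\T^n$, $n\geq 2$, we ask whether a trigonometric series whose spherical partial sums tend to zero outside $E$ must be trivial. Bourgain proved this for empty $E$, and Ash and Wang proved it for countable $E$. We prove it for every set of Hausdorff dimension less than $\max\{1,n-2\}$. The set need not be closed or Borel, and no growth condition is imposed on the coefficients. For $n\neq 3$ the bound is optimal: the least dimension of a set of multiplicity is $1$ if $n=2$ and $n-2$ if $n\geq 4$. For $n=3$ we show that the critical dimension lies between $1$ and $2$.
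\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{S:intro}

A classical problem of harmonic analysis is to decide which sets can be ignored when a trigonometric series is identified from its sum. We consider this problem for series
\begin{equation}\label{E:series}
\sum_{m\in\Z^n}c_me_m(x),\qquad e_m(x):=e^{2\pi i m\cdot x},\quad x\in\T^n=\R^n/\Z^n,
\end{equation}
with arbitrary complex coefficients, and for their spherical partial sums
\[
S_R(x):=\sum_{|m|\leq R}c_me_m(x).
\]
A set $E\subset\T^n$ is a \emph{set of uniqueness} if, for every series \eqref{E:series},
\begin{equation}\label{E:U}
\lim_{R\to\infty}S_R(x)=0\ \text{ for all $x\notin E$}\qquad\text{implies}\qquad c_m=0\ \text{ for all $m$.}
\end{equation}
Otherwise it is a \emph{set of multiplicity}.

For $n=1$ the empty set is a set of uniqueness by Cantor's theorem, and Young extended this to countable sets. Menshov found a set of multiplicity of measure zero; see \cite[Chapter IX]{Zygmund} for these results. Ivashev-Musatov \cite{IM62} showed that compact sets of multiplicity can even have Hausdorff dimension zero. On the circle, therefore, no bound on the dimension of $E$ guarantees \eqref{E:U}.

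For $n\geq 2$ the case $E=\emptyset$ is already difficult. For $n=2$ it follows from the work of Shapiro \cite{Shapiro57} and the Cantor--Lebesgue theorem of Cooke \cite{Cooke71}, see also \cite{Zygmund72}. For $n\geq 3$ it was settled by Bourgain \cite{Bourgain96}, using a coefficient estimate of Connes \cite{Connes76}. Ash and Wang then treated single points \cite{AW00} and countable sets \cite{AW02}. Uncountable sets of uniqueness, such as the $H^J$-sets, were obtained from arithmetic conditions in \cite{Shapiro72} for $n=2$ and in \cite{AW02} for general $n$. Closed sets of zero logarithmic capacity were treated in \cite{Shapiro54} for a restricted class of double series. Burq, Germain, Sorella and Zhu \cite[Section 2.1.1]{BGSZ} recently pointed out that it is still poorly understood which exceptional sets can be allowed. For unrestricted series we know of no earlier result that covers all sets of dimension zero.

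In this paper we study how large a set of multiplicity has to be, that is, we study the number
\begin{equation}\label{E:gamma}
\gamma_n:=\inf\{\dim_H E:\ E\subset\T^n\ \text{is a set of multiplicity}\}.
\end{equation}
We have $\gamma_1=0$, and series depending on one variable show that $\gamma_n\leq n-1$. Our results, Theorems \ref{T:main} and \ref{T:example} and Corollary \ref{C:gamma}, give
\[
\gamma_2=1,\qquad 1\leq\gamma_3\leq 2,\qquad \gamma_n=n-2\quad\text{for } n\geq 4.
\]
Thus in several variables, unlike in one, small dimension does force uniqueness. The one-variable examples are optimal for $n=2$, but not for $n\geq 4$. We do not determine $\gamma_3$.

The proof of the lower bounds has three steps. First we show that the series defines a distribution $T$ with at most a prescribed singularity. Next we multiply $T$ by an infinite product of cut-off functions. If $T\neq 0$, this gives a non-zero distribution $U$ whose support misses $E$, and by Baire's theorem we may assume that the partial sums are uniformly bounded on this support. In the plane the general coefficient estimate is too weak for the second step. There we prove a better estimate in one cone of frequencies, and construct cut-offs whose spectra lie essentially in that cone. In the last step we test $U$ against a weighted mean of the series. Truncating the mean does not change the result, and this leads to a self-improving inequality which forces $U=0$. We do not use the earlier uniqueness theorems, so the case $E=\emptyset$ gives a different proof of Bourgain's theorem.

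Several ingredients come from earlier work. Kozma and Olevskii \cite{KO} combined Baire's theorem on the support with Parseval's identity to study convergence along subsequences in one variable. The fact that truncation preserves $L^p$-smoothness up to order $1+\frac1p$ goes back to Bourdaud and Meyer \cite{BM91}, see also Savar\'e \cite{Savare96}. We use slowly varying weights in the manner of Agmon \cite{Agmon82}. The first step rests on an observability inequality from \cite{BGSZ}, which in turn uses ideas of \cite{Connes76} and the decoupling theorem of Bourgain and Demeter \cite{BD15}.

Section \ref{S:results} contains notation, the main results and their consequences. The examples for $n\geq 4$ are constructed in Section \ref{S:example}. The three steps just described are carried out in Sections \ref{S:coeff}, \ref{S:cutoff} and \ref{S:proof}.

We identify functions on $\T^n$ with periodic functions on $\R^n$. We write $|F|$ for the Lebesgue measure of $F$ and $\|\cdot\|_p$ for the norm of $L^p(\T^n)$. The spectrum of a function is the support of its sequence of Fourier coefficients. The letter $C$ denotes constants that may change from line to line.

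\section{Notation and the main uniqueness results}\label{S:results}

Given a series \eqref{E:series}, we set $S^*(x):=\sup_{R\geq 0}|S_R(x)|$. This function is lower semicontinuous, and it is finite wherever the series converges spherically. For $n\geq 2$ let
\[
d_n:=\max\{1,n-2\}.
\]

\begin{theorem}\label{T:main}
Let $n\geq 2$ and let $E\subset\T^n$ be any set with $\dim_HE<d_n$. Suppose that the series \eqref{E:series} satisfies
\begin{equation}\label{E:bounded}
S^*(x)<\infty,\qquad x\in\T^n\setminus E,
\end{equation}
and
\begin{equation}\label{E:ae}
\lim_{R\to\infty}S_R(x)=0\qquad\text{for almost every } x\in\T^n.
\end{equation}
Then $c_m=0$ for all $m$. In particular, $E$ is a set of uniqueness.
\end{theorem}

The next result shows that the exponent $n-2$ cannot be increased for $n\geq4$.

\begin{theorem}\label{T:example}
There are compact sets $K_1,K_2\subset\T^2$ of Hausdorff dimension zero and a non-zero finite positive measure on $\T^4$ whose Fourier series converges spherically to zero at every point outside
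\[
(K_1\times\T^2)\cup(\T^2\times K_2).
\]
\end{theorem}

\begin{corollary}\label{C:gamma}
We have $\gamma_2=1$ and $\gamma_n=n-2$ for $n\geq 4$. In these cases the infimum in \eqref{E:gamma} is attained by a compact set. Moreover, $1\leq\gamma_3\leq 2$.
\end{corollary}

\begin{proof}
Theorem \ref{T:main} gives $\gamma_n\geq d_n$. A series on $\T^j$ can be regarded as a series on $\T^n$, $n>j$, with the same partial sums. Hence, if $K\subset\T^j$ is a compact set of multiplicity, then so is $K\times\T^{n-j}$. This product has dimension $\dim_HK+n-j$, see \cite[Chapter 8]{Mattila}. For $n=2,3$ take $j=1$ and a compact set of multiplicity of dimension zero \cite{IM62}. For $n\geq 4$ take $j=4$ and the two-dimensional set in Theorem \ref{T:example}.
\end{proof}

\begin{remark}\mbox{}
\begin{enumerate}
\item[(i)] Sets of zero outer logarithmic capacity have dimension zero. All such sets in $\T^2$ are therefore sets of uniqueness, without any restriction on the series.
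\item[(ii)] On the circle, the support of a non-zero measure whose Fourier coefficients tend to zero is a set of multiplicity. For $n\geq 2$ this fails: Salem sets of dimension less than $d_n$ are sets of uniqueness.
\item[(iii)] The hypothesis on $E$ is purely metric. In particular, it is inherited by all Lipschitz images of $E$.
\end{enumerate}
\end{remark}

We fix some notation for the proofs. Given an integer $j\geq0$, $1\leq p\leq\infty$ and $\lambda\geq 1$, let
\[
\|g\|_{j,p,\lambda}:=\sum_{|\alpha|\leq j}\lambda^{-|\alpha|}\|\partial^\alpha g\|_p .
\]
These norms decrease as $\lambda$ increases. Sobolev's inequality on balls of radius $1/\lambda$ gives
\begin{equation}\label{E:Sobolev}
\|g\|_{j,\infty,\lambda}\leq C\lambda^{n/p}\|g\|_{j+n,p,\lambda}.
\end{equation}
If the spectrum of $g$ lies in $\{|m|\leq 2\lambda\}$, then $\|g\|_{j,p,\lambda}\leq C\|g\|_p$ by Bernstein's inequality.

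Let $\vartheta$ be a smooth real function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $\mu>0$ let $V_\mu$ be the Fourier multiplier with symbol $\vartheta(|m|/\mu)$. It acts by convolution over $\R^n$ with $\mu^n\zeta(\mu\,\cdot)$, where $\zeta$ is a real even Schwartz function with integral one and vanishing higher moments. By Taylor's formula,
\begin{equation}\label{E:Jackson}
\|g-V_\mu g\|_{2,\infty,\lambda}\leq C(\lambda/\mu)^{j-2}\|g\|_{j,\infty,\lambda},\qquad j\geq 2.
\end{equation}

\section{Small sets of multiplicity}\label{S:example}

The measure in Theorem \ref{T:example} is an infinite product of the kind used to construct Salem sets, cf.\ \cite{Kaufman81}. Its factors depend alternately on the first two and on the last two variables. They are supplied by a standard random construction.

\begin{lemma}\label{L:block}
Let $0<\varepsilon<1$ and $\delta>0$. There is a nonnegative $g\in C^\infty(\T^2)$ with $\hat g(0)=1$ and
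\[
|\hat g(m)|\leq\delta|m|^{-\varepsilon/10},\qquad m\neq 0,
\]
whose support is covered by $J$ discs of radius $r<1$, where $Jr^\varepsilon\leq\delta$.
\end{lemma}

\begin{proof}
Let $\xi\geq 0$ be a smooth function with integral one, supported in the unit disc. For small $r$ let $J:=\lceil r^{-\varepsilon/2}\rceil$, and let $x_1,\dots,x_J$ be independent and uniformly distributed in $\T^2$. By Hoeffding's inequality, for each $m\neq0$ the estimate
\[
\Big|\frac1J\sum_{j=1}^Je_{-m}(x_j)\Big|\leq r^{\varepsilon/4}\log\frac1r
\]
fails with probability at most $4\exp(-\frac14\log^2 r)$. We can therefore choose the points so that it holds for all $0<|m|\leq r^{-2}$. Let $g$ be the periodization of $J^{-1}\sum_jr^{-2}\xi((\cdot-x_j)/r)$. For $0<|m|\leq r^{-2}$ and small $r$ we get $|\hat g(m)|\leq\delta r^{\varepsilon/5}\leq\delta|m|^{-\varepsilon/10}$. For $|m|>r^{-2}$ we have $|\hat g(m)|\leq C(r|m|)^{-1}\leq C|m|^{-1/2}$. All requirements hold once $r$ is small enough.
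\end{proof}

\begin{proof}[Proof of Theorem \ref{T:example}]
We write points of $\T^4$ as $(x,y)\in\T^2\times\T^2$, and $S_RD$ for the spherical Fourier sums of a function or measure $D$.

We begin with one step of the construction. Let $A,B\in C^\infty(\T^2)$, let $g$ be as in Lemma \ref{L:block}, and set $a:=A(g-1)$ and $D(x,y):=a(x)B(y)$. Since $\hat A$ decays rapidly, $|\hat a(m)|\leq C(A)\delta(1+|m|)^{-\varepsilon/10}$. By the divisor bound, the circle $|m|^2=l$ contains at most $C(\varepsilon)(1+l)^{\varepsilon/20}$ lattice points. Consequently
\begin{equation}\label{E:circles}
\sum_{|m|^2=l}|\hat a(m)|\leq C(A,\varepsilon)\,\delta,\qquad l=0,1,2,\dots.
\end{equation}
For $t\in\R$ let $\sigma_t:=\sum_{|m|^2\leq t}\hat a(m)e_m$. If $B(y)=0$, then
\[
S_RD(x,y)=S_RD(x,y)-B(y)\sigma_{R^2}(x)=\sum_{m\in\Z^2}\hat B(m)e_m(y)\big(\sigma_{R^2-|m|^2}(x)-\sigma_{R^2}(x)\big).
\]
The difference on the right involves at most $|m|^2$ circles. Hence \eqref{E:circles} gives
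\begin{equation}\label{E:onestep}
\sup_R|S_RD(x,y)|\leq C(A,\varepsilon)\,\delta\sum_m|m|^2|\hat B(m)|\qquad\text{whenever } B(y)=0.
\end{equation}

Now let $A_0=B_0=1$. For odd $k$ set $A_k:=A_{k-1}g_k$ and $B_k:=B_{k-1}$, and for even $k$ set $A_k:=A_{k-1}$ and $B_k:=B_{k-1}g_k$. Here $g_k$ is given by Lemma \ref{L:block} with $\varepsilon=\frac1{k+1}$ and some $\delta\leq\frac1{k+1}$. Write $G_k(x,y):=A_k(x)B_k(y)$ and $D_k:=G_k-G_{k-1}$. We use \eqref{E:circles} and \eqref{E:onestep}, with $x$ and $y$ interchanged for even $k$, to choose $\delta$ so small that $\sup_m|\hat D_k(m)|\leq 4^{-k}$ and
\[
\sup_R|S_RD_k(x,y)|\leq 4^{-k}\qquad\text{whenever } A_{k-1}(x)=B_{k-1}(y)=0.
\]
The nonnegative functions $G_k$ then converge weakly to a finite positive measure $\mu$ of mass at least $\frac23$. The sets $K_1:=\bigcap_k\supp A_k$ and $K_2:=\bigcap_k\supp B_k$ have dimension zero by the covering property in Lemma \ref{L:block}.

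Let $x\notin K_1$ and $y\notin K_2$. For all large $k$ we have $A_k(x)=B_k(y)=0$, and hence
\[
\sup_R|S_R\mu(x,y)-S_RG_k(x,y)|\leq\sum_{i>k}4^{-i}.
\]
Since $G_k$ is smooth, $S_RG_k(x,y)\to G_k(x,y)=0$ as $R\to\infty$. Letting $k\to\infty$, we obtain $S_R\mu(x,y)\to0$.
\end{proof}

\section{Bounds for the coefficients}\label{S:coeff}

The rest of the paper is devoted to Theorem \ref{T:main}. The real and imaginary parts of $S_R$ are the spherical sums of two series that satisfy the same hypotheses. We therefore assume from now on that $c_{-m}=\overline{c_m}$, so that $S_R$ is real.

The set $E$ may be residual, so Baire's theorem need not provide a ball on which $S^*$ is bounded. We replace balls by the sets in the next lemma. The lemma is a special case of the observability theorem in \cite[Section 1.5.2]{BGSZ}; we include a proof for completeness.

\begin{lemma}\label{L:obs}
Let $F\subset\T^n$ be measurable, with $|F|>0$ and $|F\triangle(F+h)|\leq C|h|^\varepsilon$ for some $\varepsilon>0$ and all $h\in\R^n$. Then there is $c>0$ such that
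\begin{equation}\label{E:obs}
\int_F|u|^2\geq c\|u\|_2^2
\end{equation}
for every $u$ whose spectrum lies on a sphere centered at the origin.
\end{lemma}

\begin{proof}
Let $r:=\frac{n+2}2$ and $p:=\frac{2(n+2)}n$, so that $\frac1r+\frac2p=1$. By \cite[Theorem 2.4]{BD15}, for every $\delta>0$,
\[
\Big\|\sum_{|m|\leq\lambda}a_me^{2\pi i(m\cdot x+|m|^2t)}\Big\|_{L^p(\T^{n+1})}\leq C_\delta\lambda^\delta\Big(\sum_m|a_m|^2\Big)^{1/2},\qquad \lambda\geq1.
\]
Suppose that the spectrum of $w$ lies on a sphere centered at the origin, and within distance $\lambda$ of $m_0\in\Z^n$. The function $\sum_m\hat w(m)e^{2\pi i((m-m_0)\cdot x+|m-m_0|^2t)}$ has modulus $|w(x-2tm_0)|$, so $\|w\|_p\leq C_\delta\lambda^\delta\|w\|_2$.

Let $f:=\mathbf 1_F$. The function $f_\lambda:=(V_{2\lambda}-V_\lambda)f$ has spectrum in $\{|m|\leq 4\lambda\}$, and $\|f_\lambda\|_r\leq C\lambda^{-\varepsilon/r}$. Split $u=\sum_Qu_Q$ according to a partition of frequency space into cubes of side $4\lambda$. In the integral below each cube interacts with a bounded number of others, so
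\[
\Big|\int f_\lambda|u|^2\Big|\leq C\|f_\lambda\|_r\sum_Q\|u_Q\|_p^2\leq C\lambda^{-\varepsilon/(2r)}\|u\|_2^2.
\]
Summing over $\lambda=2^iD$, $i\geq0$, we find that
\begin{equation}\label{E:tail}
\Big|\int(f-V_Df)|u|^2\Big|\leq CD^{-\varepsilon/(2r)}\|u\|_2^2,\qquad D\geq 1.
\end{equation}

We now use induction on the dimension $j$ of the affine hull of the spectrum $\Lambda$ of $u$. For $j=0$ we can take $c=|F|$. Suppose that \eqref{E:obs} holds with a constant $c$ in dimensions less than $j$, and choose $D$ so that the right-hand side of \eqref{E:tail} is at most $\frac c4\|u\|_2^2$. Join two points of $\Lambda$ if their distance is at most $2D$, and let $u=\sum_iu_i$ be the decomposition according to the connected components. Then $\int V_Df\,|u|^2=\sum_i\int V_Df\,|u_i|^2$. If every component has affine dimension less than $j$, then \eqref{E:tail}, applied to $u$ and to each $u_i$, gives \eqref{E:obs} with constant $\frac c2$.

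To treat the remaining case, we note that the diameters of the components are bounded in terms of $D$ and $n$. Otherwise translation and a diagonal argument would give an infinite sequence of distinct lattice points, each initial segment of which lies on a sphere. A sufficiently long initial segment spans the affine hull of the sequence, and only one sphere in this affine space contains it. The whole sequence would lie on that sphere, which is impossible.

Up to translation there are therefore only finitely many possible components. If one component has affine dimension $j$, it determines a unique sphere in the affine hull of $\Lambda$, and this sphere contains $\Lambda$. Hence the diameter of $\Lambda$ is bounded in terms of $D$ and $n$. After multiplication by a character, $u$ then belongs to a fixed finite-dimensional space of trigonometric polynomials. On this space $\|\cdot\|_{L^2(F)}$ is a norm, and \eqref{E:obs} follows.
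\end{proof}

\begin{proposition}\label{P:spheres}
If $\dim_HE<n$ and \eqref{E:bounded} holds, then $\sup_l\sum_{|m|^2=l}|c_m|^2<\infty$.
\end{proposition}

\begin{proof}
Choose $d$ with $\max\{\dim_HE,n-1\}<d<n$. Cover $E$ by open balls $B_i$ of radii $r_i$, with $\sum_ir_i^d$ so small that the compact set $F_0:=\T^n\setminus\bigcup_iB_i$ has positive measure. Since
\[
|B_i\triangle(B_i+h)|\leq C\min\{r_i^n,r_i^{n-1}|h|\}\leq Cr_i^d|h|^{n-d},
\]
we have $|F_0\triangle(F_0+h)|\leq C|h|^{n-d}$. Let $F_1\subset F_0$ be the support of the measure $\mathbf 1_{F_0}\,dx$, so that $|F_0\setminus F_1|=0$. By Baire's theorem there is an open ball $B$ meeting $F_1$ such that $S^*$ is bounded on $F:=F_1\cap B$. The set $F$ satisfies the hypotheses of Lemma \ref{L:obs}, and the functions $\sum_{|m|^2=l}c_me_m$ are uniformly bounded on $F$.
\end{proof}

Under the hypotheses of Proposition \ref{P:spheres} the series \eqref{E:series} defines a real distribution $T$. For all $\lambda\geq 1$ we have
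\begin{equation}\label{E:growth}
\sum_m|c_m|^2\Big(1+\frac{|m|^2}{\lambda^2}\Big)^{-2}\leq C\lambda^2,\qquad\text{and hence}\qquad|\langle T,g\rangle|\leq C\lambda\|g\|_{2,2,\lambda}.
\end{equation}
In the plane we can gain half a derivative in some directions. The argument is of Ingham type \cite{Ingham36}: in suitable sectors the lattice points of a thin annulus are widely separated.

\begin{proposition}\label{P:cone}
Let $n=2$, $\dim_HE<1$, and suppose that \eqref{E:bounded} holds. Then there is a nonempty open cone $\Gamma\subset\R^2$ such that
\begin{equation}\label{E:cone}
\sum_{m\in\Gamma,\ |m|\leq R}|c_m|^2\leq CR,\qquad R\geq1.
\end{equation}
\end{proposition}

\begin{proof}
For almost every $y\in\T$ the circle $\T\times\{y\}$ misses $E$. On each such circle, Baire's theorem gives an interval with rational endpoints on which $S^*$ is bounded by an integer. There are countably many choices of interval and integer. We thus obtain an open interval $I$, a closed set $A\subset\T$ of positive measure and a number $M$ such that $S^*\leq M$ on $I\times A$. Fix $\chi\in C_c^\infty(I)$ with $\hat\chi(0)=1$, and an integer $D\geq1$ with $\sum_{|i|>D}|\hat\chi(i)|\leq\frac12$.

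Let $\varphi(t):=\sqrt{1-t^2}$. Near a point where $\varphi'$ is irrational we can find a nondegenerate compact interval $J'\subset(0,1)$ and $\beta\in(0,\frac12]$ such that
\begin{equation}\label{E:irrational}
\dist(i\varphi'(t),\Z)\geq\beta,\qquad t\in J',\quad i=1,\dots,D.
\end{equation}
Let $J$ be a nondegenerate compact interval in the interior of $J'$, and let $w:=\frac\beta2\min_{J'}\varphi$. For large $R$ set $\Lambda:=\{m\in\Z^2:R<|m|\leq R+w\}$, and write
\[
u(x,y):=(S_{R+w}-S_R)(x,y)=\sum_{j\in\Z}b_j(y)e^{2\pi ijx}.
\]
If $(j,m_2)\in\Lambda$ and $j\in RJ'$, then
\[
0<|m_2|-R\varphi(j/R)\leq\frac{2Rw+w^2}{2R\varphi(j/R)}<\beta.
\]
Hence $|m_2|$ is determined by $j$; we denote it by $l_j$. By the mean value theorem and \eqref{E:irrational}, two different such $j$ are more than $D$ apart. The coefficients are bounded by Proposition \ref{P:spheres}, so $|b_j|\leq C$ for $j\in RJ'$, and $|b_j|\leq CR$ for all $j$.

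Let $X$ be the set of $j\in RJ$ that occur as first coordinates of points of $\Lambda$. For $j\in X$ the $j$-th Fourier coefficient of $\chi u(\cdot,y)$ equals
\[
b_j(y)+\sum_{i\in X\setminus\{j\}}\hat\chi(j-i)b_i(y)+\sum_{i\notin RJ}\hat\chi(j-i)b_i(y).
\]
For $y\in A$ these coefficients are bounded in $\ell^2(X)$, uniformly in $R$ and $y$. The second term has norm at most $\frac12\|b(y)\|_{\ell^2(X)}$, by the separation of $X$. Since $\hat\chi$ decays rapidly, the third term is bounded by $C(1+\dist(j,\R\setminus RJ))^{-1}+CR^{-1}$, so it too is bounded in $\ell^2(X)$. It follows that $\sum_{j\in X}|b_j(y)|^2\leq C$ for $y\in A$.

For $j\in X$ we have $b_j(y)=c_{j,l_j}e^{2\pi il_jy}+c_{j,-l_j}e^{-2\pi il_jy}$ and $l_j\geq R\min_{J'}\varphi$. By the Riemann--Lebesgue lemma for $\mathbf 1_A$,
\[
\int_A|b_j|^2\geq\tfrac12|A|\big(|c_{j,l_j}|^2+|c_{j,-l_j}|^2\big)
\]
when $R$ is large. Thus $\sum_{m\in\Lambda,\,m_1\in RJ}|c_m|^2\leq C$. Let $J''$ be a nonempty open interval whose closure lies in the interior of $J$, and let $\Gamma:=\{\xi\neq0:\xi_1/|\xi|\in J''\}$. For large $R$, every $m\in\Lambda\cap\Gamma$ has $m_1\in RJ$. Summing over consecutive annuli of width $w$ gives \eqref{E:cone}.
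\end{proof}

\section{Cut-off functions}\label{S:cutoff}

We call a smooth function $f\geq0$ \emph{flat at scale} $N\geq1$ if
\begin{equation}\label{E:flat}
|\partial^\alpha f|\leq C_{\alpha,\theta}N^{|\alpha|}f^{1-\theta}\qquad\text{for all multiindices $\alpha$ and all } 0<\theta<1.
\end{equation}
For a family of functions the constants are understood to be uniform. The case $\alpha=0$ says that $f$ is bounded. Sums and products of a bounded number of flat functions are flat at the largest of their scales. If $0\leq\omega_0\leq1$ is smooth with bounded derivatives, then $\exp(1-1/\omega_0)$ is flat at scale $1$. In particular, we can fix a flat function $0\leq\omega_n\leq1$ on $\R^n$ which vanishes for $|x|\leq\sqrt n$ and equals $1$ for $|x|\geq2\sqrt n$.

\begin{proposition}\label{P:cutoff}
Let $n\geq2$, $\dim_HE<d_n$, and suppose that \eqref{E:bounded} holds. There are $\kappa\in(0,1]$ and $b_0>1$ with the following property. For each $b\in(1,b_0)$ there are $\eta\in(0,b-1)$ and an integer $L\geq2$ such that, with
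\[
N_k:=2^{\lfloor b^k\rfloor},\qquad\lambda_k:=2^{(1+\eta)b^k},
\]
for every sufficiently large $k_0$ there are $f_k\in C^\infty(\T^n)$, $k>k_0$, for which
\begin{enumerate}
\item[(i)] $0\leq f_k\leq1+2^{-k}$, and $f_k$ is flat at scale $N_k$;
\item[(ii)] every point of $E$ has a neighborhood on which some $f_k$ vanishes;
\item[(iii)] $|\langle T,(1-f_k)g\rangle|\leq CN_k^{-\kappa}\|g\|_{L,\infty,\lambda_{k-1}}$ for all $g\in C^\infty(\T^n)$.
\end{enumerate}
The constants in \textup{(i)} and \textup{(iii)} do not depend on $k$, $k_0$ or $g$.
\end{proposition}

It will be important that $\kappa$ does not depend on $b$.

\begin{proof}
Fix $\dim_HE<d'<d<d_n$. For $n\geq3$ let $b_0:=d/d'$ and $\eta:=(b-1)/2$. For $n=2$ let
\[
b_0:=\min\Big\{\frac d{d'},\frac2{1+d}\Big\},\qquad\eta:=\frac{(b-1)(1-d)}4 .
\]
We take $k_0$ so large that $N_k<\lambda_k<N_{k+1}$ for $k\geq k_0$.

\emph{Step 1: a covering of $E$.} We use a standard stopping argument, cf.\ \cite{KT01}. Let $\mathcal D_k$ be the partition of $\T^n$ into dyadic cubes $Q$ of side $\ell(Q)=N_k^{-1}$. A ball of diameter $r\in(N_{k+1}^{-1},N_k^{-1}]$ meets at most $3^n$ cubes of $\mathcal D_k$, and $N_k^{-d}\leq2^dN_{k+1}^{-d/b}\leq2^dr^{d'}$. Since $d'>\dim_HE$, there is a covering $\mathcal C\subset\bigcup_{k>k_0}\mathcal D_k$ of $E$ with $\sum_{Q\in\mathcal C}\ell(Q)^d<N_{k_0}^{-d}$. Call a cube $Q\in\bigcup_{k\geq k_0}\mathcal D_k$ heavy if
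\[
\sum_{Q'\in\mathcal C,\ Q'\subset Q}\ell(Q')^d\geq\ell(Q)^d .
\]
All cubes of $\mathcal C$ are heavy, and no cube of $\mathcal D_{k_0}$ is. Let $\mathcal Q_k$ be the family of maximal heavy cubes that belong to $\mathcal D_k$. The families $\mathcal Q_k$, $k>k_0$, together cover $E$. A cube of $\mathcal D_{k-1}$ containing a member of $\mathcal Q_k$ is not heavy. Therefore
\begin{equation}\label{E:count}
\#\mathcal Q_k\leq N_k^d,\qquad\#\{Q\in\mathcal Q_k:Q\subset P\}\leq(N_k/N_{k-1})^d\quad\text{for } P\in\mathcal D_{k-1}.
\end{equation}

\emph{Step 2: the case $n\geq3$.} Let $x_Q$ be the center of $Q$ and set
\[
f_k(x):=\prod_{Q\in\mathcal Q_k}\omega_n(N_k(x-x_Q)),
\]
each factor being regarded as a function on the torus. Near any point only a bounded number of factors differ from $1$, so (i) and (ii) hold. The support of $1-f_k$ has measure at most $CN_k^{d-n}$. By \eqref{E:growth} with $\lambda=N_k$,
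\[
|\langle T,(1-f_k)g\rangle|\leq CN_k^{1+(d-n)/2}\|g\|_{2,\infty,\lambda_{k-1}}.
\]
This is (iii) with $L=2$ and $\kappa=\min\{1,(n-2-d)/2\}$.

\emph{Step 3: construction for $n=2$.} The cone in Proposition \ref{P:cone} contains a primitive lattice vector. The estimates \eqref{E:growth} and \eqref{E:cone} and the assertions (i)--(iii) are preserved, up to constants, by a change of variables in $SL_2(\Z)$. We make such a change before choosing the covering in Step 1. Since $|c_{-m}|=|c_m|$, we may then assume that \eqref{E:cone} holds for
\[
\Gamma_0:=\{\xi\in\R^2:|\xi_2|\leq a|\xi_1|\}
\]
with some $a\in(0,1]$.

Fix $k>k_0$, and write $\Delta:=N_k/N_{k-1}$ and $\mu:=N_{k-1}\Delta^{(1-d)/2}$. Our choice of $\eta$ gives
\begin{equation}\label{E:scales}
\lambda_{k-1}/\mu\leq C\Delta^{-(1-d)/4}.
\end{equation}
Let $\chi_j$, $1\leq j\leq N_{k-1}$, be a partition of unity on $\T$ such that $\chi_j$ is flat at scale $N_{k-1}$ and supported within distance $N_{k-1}^{-1}$ of $j/N_{k-1}$. It is obtained by normalizing translates of a flat bump function. Consider the squares in $\mathcal Q_k$ whose closures meet $\T\times\supp\chi_j$, and let $X_j\subset\T$ be the set of first coordinates of their centers. Set
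\[
\psi_j(t):=1-\prod_{t'\in X_j}\omega_1(N_k(t-t')),\qquad t\in\T.
\]
By \eqref{E:count}, the integral of $\psi_j$ over any interval of length $1/\mu\leq1/N_{k-1}$ is at most $C\Delta^d/N_k$. Hence, in one variable,
\[
\|V_\mu(\psi_jh)\|_\infty\leq C\mu\Delta^dN_k^{-1}\|h\|_\infty=C\Delta^{-(1-d)/2}\|h\|_\infty\leq2^{-k-1}\|h\|_\infty,
\]
provided that $k_0$ is large. By the contraction principle there is a real function $r_j$ with
\[
r_j=V_\mu\big(\psi_j(1+r_j)\big),\qquad\|r_j\|_\infty\leq2^{-k}.
\]
It is a trigonometric polynomial of degree at most $2\mu\leq2N_k$, so $1+r_j$ is flat at scale $N_k$ by Bernstein's inequality. Define
\[
F_j:=(1-\psi_j)(1+r_j),\qquad f_k(x):=\sum_j F_j(x_1)\chi_j(x_2).
\]
Then (i) holds. The function $f_k$ vanishes near the closure of each square in $\mathcal Q_k$, which gives (ii). The purpose of the correction $r_j$ is the identity
\begin{equation}\label{E:nolow}
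1-F_j=(I-V_\mu)\big(\psi_j(1+r_j)\big),
\end{equation}
which shows that $1-F_j$ has no spectrum in $[-\mu,\mu]$.

\emph{Step 4: proof of \textup{(iii)} for $n=2$.} Let $\|g\|_{L,\infty,\lambda_{k-1}}\leq1$. Write $T=T'+T''$, where $T':=\sum_{m\in\Gamma_0}c_me_m$. The support of $\psi_j$ has measure at most $C\#X_j/N_k$, so \eqref{E:nolow} gives $\|1-F_j\|_{2,2,N_k}^2\leq C\#X_j/N_k$. The supports of the $\chi_j$ have bounded overlap and $\sum_j\#X_j\leq CN_k^d$. Therefore
\[
\|1-f_k\|_{2,2,N_k}^2\leq CN_k^{d-1}N_{k-1}^{-1}.
\]
By \eqref{E:cone} and the Cauchy--Schwarz inequality, $|\langle T',h\rangle|\leq CN_k^{1/2}\|h\|_{2,2,N_k}$. Since $\frac1b>\frac{1+d}2$, we obtain
\[
|\langle T',(1-f_k)g\rangle|\leq C(N_k^d/N_{k-1})^{1/2}\leq CN_k^{-(1-d)/4}.
\]

To estimate the other part, let $g_j(x):=\chi_j(x_2)g(x)$. Every frequency $m$ of $(1-F_j(x_1))V_{a\mu/4}g_j$ satisfies $|m_1|\geq\mu/2$ and $|m_2|\leq a\mu/2$, and so lies in $\Gamma_0$. Such functions are annihilated by $T''$. The bound \eqref{E:growth} also holds for $T''$. Together with \eqref{E:Jackson} and \eqref{E:scales} it yields
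\[
|\langle T'',(1-f_k)g\rangle|\leq CN_k\sum_j\|g_j-V_{a\mu/4}g_j\|_{2,\infty,\lambda_{k-1}}\leq CN_k^2\Delta^{-(L-2)(1-d)/4}.
\]
Since $\Delta$ is comparable to $N_k^{1-1/b}$, this is at most $CN_k^{-1}$ if $L$ is large enough in terms of $b$ and $d$. Thus (iii) holds with $\kappa=(1-d)/4$.
\end{proof}

\section{Supports, truncation and weighted energies}\label{S:proof}

The next proposition is the last ingredient of the proof. It says that a localized part of $T$ vanishes if the partial sums are bounded on its support.

\begin{proposition}\label{P:vanish}
Given $n\geq2$ and $\kappa\in(0,1]$, there is $b_1>1$ with the following property. Suppose that the real series \eqref{E:series} has bounded coefficients and satisfies \eqref{E:ae} and \eqref{E:growth}. Let $1<b<b_1$, let $\lambda_k>1$ satisfy $\lambda_{k+1}=\lambda_k^b$, and let $W_k$ be uniformly bounded, strictly positive smooth functions with
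\begin{equation}\label{E:slow}
\lim_{k\to\infty}\lambda_k^{-|\alpha|}\|W_k^{-1}\partial^\alpha W_k\|_\infty=0,\qquad\alpha\neq0.
\end{equation}
Let $U$ be a real distribution such that, for some integer $L\geq2$,
\begin{equation}\label{E:approx}
|\langle U-W_kT,g\rangle|\leq C\lambda_k^{-\kappa}\|g\|_{L,\infty,\lambda_k},\qquad g\in C^\infty(\T^n).
\end{equation}
If $S^*$ is bounded on $\supp U$, then $U=0$.
\end{proposition}

\begin{proof}
Let $p:=2n/\kappa$, let $q\in(1,2)$ be its conjugate exponent, and let $s:=1+\frac1p$. Fix an integer $l>p$. As $b\downarrow1$, the ratio $(b^{l+1}-1)/(b^l-1)$ tends to $1+\frac1l<s$. We choose $b_1$ so that, for $1<b<b_1$ and $\beta:=b^l$,
\begin{equation}\label{E:parameters}
\beta<q\qquad\text{and}\qquad b\beta-1<s(\beta-1).
\end{equation}
The second inequality implies $b<s$. By \eqref{E:growth} and \eqref{E:approx}, both $T$ and $U$ extend continuously to $C^L(\T^n)$. By \eqref{E:Sobolev},
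\begin{equation}\label{E:approxp}
|\langle U-W_kT,g\rangle|\leq C\|g\|_{L+n,p,\lambda_k},\qquad g\in C^{L+n}(\T^n).
\end{equation}
Below, $k$ is large and no constant depends on it. We omit the index $k$ where possible, and write $D^\alpha:=\lambda^{-|\alpha|}\partial^\alpha$.

\emph{Step 1: resolvent means.} Let $\nu:=L+2n$ and
\[
\mathcal L:=\Big(1-\lambda^{-2}\sum_{i=1}^n\partial_i^2\Big)^\nu=\sum_{|\alpha|\leq\nu}(-1)^{|\alpha|}a_\alpha D^{2\alpha},
\]
where the $a_\alpha\geq1$ are multinomial coefficients. Set $u:=\mathcal L^{-1}T$ and $v:=Wu$. Since the $c_m$ are bounded, $u$ and $v$ belong to $C^\nu$. By \eqref{E:growth} and \eqref{E:slow} we have $\|v\|_{\nu,2,\lambda}\leq C\lambda$. With $\pi_j:=(1+4\pi^2j/\lambda^2)^{-\nu}$, summation by parts gives
\[
u(x)=\sum_{j\geq0}(\pi_j-\pi_{j+1})S_{\sqrt j}(x)\qquad\text{whenever } S^*(x)<\infty.
\]
The weights are positive with sum $1$, and each tends to zero as $\lambda\to\infty$. Hence there is a number $M$, independent of $k$, such that
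\begin{equation}\label{E:v}
|v_k|\leq M\ \text{ on }\supp U,\qquad\text{and}\qquad v_k\to0\ \text{ almost everywhere.}
\end{equation}
For smooth $g$ we have
\begin{equation}\label{E:adjoint}
\langle WT,g\rangle=\int v\,W^{-1}\mathcal L(Wg),\qquad|W^{-1}\mathcal L(Wg)|\leq C\sum_{|\alpha|\leq2\nu}|D^\alpha g|.
\end{equation}
It suffices to prove that $(v_k)$ is bounded in $L^q$. Indeed, $v_k\to0$ in $L^1$ then follows from \eqref{E:v} and uniform integrability. By \eqref{E:adjoint} we get $W_kT\to0$ as distributions, and \eqref{E:approx} gives $U=0$.

\emph{Step 2: a weighted energy estimate.} Let $Z:=\sum_{|\alpha|\leq\nu}|D^\alpha v|^2$. For $0<\varepsilon<1$ define
\[
H(x):=1+(\varepsilon\lambda)^n\int_{\R^n}\frac{Z(y)\,dy}{(1+\varepsilon^2\lambda^2|x-y|^2)^{2n}},\qquad\rho:=H^{(q-2)/2}.
\]
Differentiating the kernel gives $|D^\alpha H|\leq C_\alpha\varepsilon^{|\alpha|}H$, and hence $|D^\alpha\rho|\leq C_\alpha\varepsilon^{|\alpha|}\rho$. Note also that $\rho\leq1$. By \eqref{E:slow} and the Leibniz rule, for $|\alpha|\leq\nu$ and large $k$,
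\[
D^\alpha u=W^{-1}\big(D^\alpha v+O(\varepsilon)Z^{1/2}\big),\qquad D^\alpha(W\rho v)=W\rho\big(D^\alpha v+O(\varepsilon)Z^{1/2}\big).
\]
The implied constants depend only on $n$, $\nu$ and $q$. We fix $\varepsilon$ so small that
\begin{equation}\label{E:coercive}
\langle WT,\rho v\rangle=\sum_{|\alpha|\leq\nu}a_\alpha\int D^\alpha u\,D^\alpha(W\rho v)\geq\frac12\int\rho Z.
\end{equation}
From now on constants may depend on $\varepsilon$.

Set $A=A_k:=\|H^{1/2}\|_q$ and $Y:=H^{(q-1)/2}$. Since $q<2$ and $(q-1)p=q$, we have
\begin{equation}\label{E:apriori}
1\leq A\leq C\lambda,\qquad\|Y\|_p=A^{q-1}.
\end{equation}
Sobolev's inequality on balls of radius $1/\lambda$ gives
\begin{equation}\label{E:pointwise}
|D^\alpha v|\leq CH^{1/2}\quad\text{and}\quad|D^\alpha(\rho v)|\leq CY,\qquad|\alpha|\leq L+n.
\end{equation}
In particular $\|v\|_q\leq CA$, so our task is to bound the sequence $(A_k)$. From \eqref{E:approxp}, \eqref{E:adjoint} and Bernstein's inequality we also get
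\begin{equation}\label{E:poly}
|\langle U,g\rangle|\leq CA_k\|g\|_p\qquad\text{if the spectrum of $g$ lies in }\{|m|\leq2\lambda_k\}.
\end{equation}

Partition $\T^n$ into congruent cubes $Q$ of side between $\frac1{2\lambda}$ and $\frac1\lambda$. Let $z_Q$ be the mean of $1+Z$ over $Q$, and let $\bar z:=\sum_Qz_Q\mathbf 1_Q$. We have
\[
H(x)\leq C\sum_Qz_Q(1+\lambda\dist(x,Q))^{-4n},
\]
where the sum runs over the periodic extension of the partition to $\R^n$. The function $t\mapsto t^{q/2}$ is subadditive and $2nq>n$, so $A^q\leq C\int\bar z^{q/2}$. By H\"older's inequality,
\[
A^q\leq C\int(\rho\bar z)^{q/2}\big(H^{q/2}\big)^{1-q/2}\leq C\Big(\int\rho\bar z\Big)^{q/2}\big(A^q\big)^{1-q/2}.
\]
The weight $\rho$ is comparable to a constant on each cube, so $A^q\leq C\int\rho(1+Z)$. Combining this with \eqref{E:coercive}, \eqref{E:approxp}, \eqref{E:apriori} and \eqref{E:pointwise}, we arrive at
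\begin{equation}\label{E:energy}
A^q\leq C\big(A^{q-1}+|\langle U,\rho v\rangle|\big).
\end{equation}

\emph{Step 3: truncation.} Fix a real $\tau\in C_c^\infty(\R)$ with $\tau(t)=t$ for $|t|\leq M+1$, and let $G:=\rho\,\tau(v)$. By \eqref{E:v} the function $\rho v-G$ vanishes near $\supp U$. Thus
\begin{equation}\label{E:truncate}
\langle U,\rho v\rangle=\langle U,G\rangle,\qquad\|G\|_\infty\leq C.
\end{equation}
We claim that
\begin{equation}\label{E:second}
\|G(\cdot+h)-2G+G(\cdot-h)\|_p\leq C(\lambda|h|)^sA^{q-1},\qquad h\in\R^n.
\end{equation}
Let $\delta:=\lambda|h|$. For $\delta\geq1$ the claim follows from \eqref{E:truncate}, so let $0<\delta<1$. Write $D$ for $\lambda^{-1}$ times the derivative in the direction $h/|h|$. The second difference equals $\delta\int_0^1\big(DG(\cdot+th)-DG(\cdot+(t-1)h)\big)\,dt$. It is therefore enough to show that
\begin{equation}\label{E:first}
\|DG(\cdot+h)-DG\|_p^p\leq C\delta A^q.
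\end{equation}

Let $w:=\rho\,Dv$, so that $DG=\tau(v)D\rho+w\,\tau'(v)$. By \eqref{E:pointwise}, the functions $w$, $Dw$ and $D(\tau(v)D\rho)$ are bounded in modulus by $CY$. On the segment from $x$ to $x+h$ the function $Y$ is comparable to $Y(x)$. Hence $|w(x+th)-w(x)|\leq C_1\delta Y(x)$ for $0\leq t\leq1$, and
\[
|DG(x+h)-DG(x)|\leq C\delta Y(x)+|w(x)|\,\big|\tau'(v(x+h))-\tau'(v(x))\big|.
\]
If $|w(x)|\leq2C_1\delta Y(x)$, the last term is at most $C\delta Y(x)$. Otherwise $|w(x)|\leq2|w(x+th)|$ for $0\leq t\leq1$. Since $\tau'$ is bounded, the $p$-th power of the last term is then at most
\[
C\delta\int_0^1\big(|w|^p|\tau''(v)||Dv|\big)(x+th)\,dt.
\]
The function $\Theta(t):=\int_0^t|\tau''|$ is bounded, and $w$ has the same sign as $Dv$. Integration by parts on $\T^n$ gives
\[
\int|w|^p|\tau''(v)||Dv|=\int|w|^{p-1}w\,D(\Theta(v))=-p\int|w|^{p-1}(Dw)\,\Theta(v)\leq C\int Y^p=CA^q.
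\]
This proves \eqref{E:first}, and hence \eqref{E:second}. The kernel of $V_\mu$ is even, rapidly decreasing and has integral one, so \eqref{E:second} implies
\begin{equation}\label{E:Gapprox}
\|G-V_\mu G\|_p\leq C(\lambda/\mu)^sA^{q-1},\qquad\mu>0.
\end{equation}

\emph{Step 4: iteration.} Since $G\in C^L$, the expansion
\[
G=V_{\lambda_{k+l}}G+\sum_{i\geq k+l}(V_{\lambda_{i+1}}-V_{\lambda_i})G
\]
converges in $C^L$. We apply \eqref{E:poly} to each term, using \eqref{E:truncate} for the first and \eqref{E:Gapprox} for the others. This gives
\[
|\langle U,G\rangle|\leq CA_{k+l}+CA_k^{q-1}\Sigma_k,\qquad\text{where}\quad\Sigma_k:=\sum_{i\geq k+l}(\lambda_k/\lambda_i)^sA_{i+1}.
\]
The sum converges by \eqref{E:apriori}, because $b<s$. Inserting this into \eqref{E:energy} and using $A_{k+l}\geq1$, we obtain
\begin{equation}\label{E:recursion}
A_k\leq C\big(A_{k+l}^{1/q}+\Sigma_k\big).
\end{equation}

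Let $\sigma:=\limsup_k\log A_k/\log\lambda_k$, so that $0\leq\sigma\leq1$. For $\sigma<\sigma'<s/b$ we have $A_{i+1}\leq C\lambda_i^{b\sigma'}$, and therefore
\begin{equation}\label{E:Sigma}
\Sigma_k\leq C\lambda_k^s\lambda_{k+l}^{b\sigma'-s}=C\lambda_k^{b\beta\sigma'-s(\beta-1)}.
\end{equation}
Letting $\sigma'\downarrow\sigma$ in \eqref{E:recursion} and \eqref{E:Sigma} gives
\[
\sigma\leq\max\big\{\beta\sigma/q,\ b\beta\sigma-s(\beta-1)\big\}.
\]
By \eqref{E:parameters} and $\sigma\leq1$, the second entry is strictly less than $\sigma$. Thus $\sigma\leq\beta\sigma/q$, which forces $\sigma=0$.

Now \eqref{E:Sigma} with small $\sigma'$ shows that $\Sigma_k\to0$. Hence $A_k\leq CA_{k+l}^{1/q}$ for all large $k$. Iterating $j$ times and using \eqref{E:apriori}, we find that
\[
\log A_k\leq C+q^{-j}\log A_{k+jl}\leq C+(\beta/q)^j\log\lambda_k,
\]
with $C$ independent of $j$ and $k$. Letting $j\to\infty$ shows that $(A_k)$ is bounded.
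\end{proof}

It remains to combine the preceding results.

\begin{proof}[Proof of Theorem \ref{T:main}]
By Proposition \ref{P:spheres} the coefficients are bounded and \eqref{E:growth} holds. Suppose that $T\neq0$. Let $\kappa$ and $b_0$ be as in Proposition \ref{P:cutoff}, let $b_1$ be as in Proposition \ref{P:vanish}, and fix $1<b<\min\{b_0,b_1\}$. With the notation of Proposition \ref{P:cutoff}, set
\[
\phi_{k_0}:=1,\qquad\phi_k:=\prod_{k_0<i\leq k}f_i.
\]
All products of distinct $f_i$ are bounded by $\prod_{i\geq1}(1+2^{-i})$. In each term of the Leibniz expansion of $\partial^\alpha\phi_k$ at most $|\alpha|$ factors are differentiated. Therefore
\[
|\partial^\alpha\phi_k|\leq C_{\alpha,\theta}\Big(\sum_{k_0<i\leq k}N_i\Big)^{|\alpha|}\phi_k^{1-\theta}\leq C_{\alpha,\theta}(2N_k)^{|\alpha|}\phi_k^{1-\theta},\qquad \alpha\neq0.
\]
Thus $\phi_k$ is flat at scale $N_k$, uniformly in $k$ and $k_0$.

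Since $\phi_{i-1}-\phi_i=(1-f_i)\phi_{i-1}$, Proposition \ref{P:cutoff} (iii) shows that $\phi_kT$ converges to a real distribution $U_0$, and that
\begin{equation}\label{E:U0}
|\langle U_0-\phi_kT,g\rangle|\leq C\sum_{i>k}N_i^{-\kappa}\|g\|_{L,\infty,\lambda_{i-1}}\leq C\lambda_k^{-\kappa}\|g\|_{L,\infty,\lambda_k},\qquad k\geq k_0.
\end{equation}
The constant is independent of $k_0$. Taking $k=k_0$ and a fixed $g$ with $\langle T,g\rangle\neq0$, we see that $U_0\neq0$ if $k_0$ is large enough. We fix such a $k_0$.

By Proposition \ref{P:cutoff} (ii) the nonempty compact set $\supp U_0$ misses $E$, so $S^*$ is finite on it. By Baire's theorem there is an open ball $B$ meeting $\supp U_0$ such that $S^*$ is bounded on $B\cap\supp U_0$. Choose a flat function $\chi$ that is supported in $B$ and positive at some point of $\supp U_0$. Then $U:=\chi U_0$ is non-zero, and $S^*$ is bounded on $\supp U$.

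Finally, let $W_k:=\chi\phi_k+\lambda_k^{-2}$. These functions are strictly positive and uniformly bounded. For $\alpha\neq0$, flatness gives
\[
\lambda_k^{-|\alpha|}|\partial^\alpha W_k|\leq C_{\alpha,\theta}\frac{N_k}{\lambda_k}W_k^{1-\theta}\leq C_{\alpha,\theta}\lambda_k^{2\theta-\eta/(1+\eta)}W_k,
\]
and choosing $\theta$ small yields \eqref{E:slow}. Condition \eqref{E:approx} follows from \eqref{E:U0}, applied to $\chi g$, and from the bound $\lambda_k^{-2}|\langle T,g\rangle|\leq C\lambda_k^{-1}\|g\|_{2,2,\lambda_k}$ given by \eqref{E:growth}. Proposition \ref{P:vanish} now shows that $U=0$, a contradiction. Hence $T=0$, that is, all coefficients $c_m$ vanish.
\end{proof}

\end{document}
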